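\documentclass[twoside]{amsart}

\usepackage{amsmath, amsfonts, amsthm, amssymb}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\QQ{{\mathbb Q}}
\def\EE{{\mathbb E}}
\def\fg{{\mathfrak g}}
\def\fa{{\mathfrak a}}
\def\fn{{\mathfrak n}}
\def\fp{{\mathfrak p}}
\def\fk{{\mathfrak k}}
\def\cL{{\mathcal L}}
\def\cT{{\mathcal T}}
\def\cE{{\mathcal E}}
\def\one{{\mathbf 1}}
\def\SL{\mathrm{SL}}
\def\Ad{\mathrm{Ad}}
\def\ad{\mathrm{ad}\,}
\def\supp{\mathrm{supp}\,}
\def\p{\partial}

\begin{document}

\title[Haar components in higher rank]{Incoming and outgoing waves and a Haar component for quantum limits in higher rank}
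\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider joint eigenfunctions on a compact quotient of a split simple Lie group of rank $r\geq 2$, with spectral parameters away from the walls. We show that, unless the group has type $G_2$, every quantum limit dominates a fixed multiple of Haar measure. The multiple is $2^{-r}$ ($2^{-9}$ for $E_8$), whatever the lattice. A Haar component was known for $\SL_3(\RR)$ and for lattices of $\SL_n(\RR)$ coming from division algebras. For the latter we show that its weight is at least $1/2$.
\end{abstract}

\maketitle

\section{Introduction}
\label{S:intro}

This paper is about the high frequency behaviour of joint eigenfunctions on compact locally symmetric spaces of higher rank. The quantum unique ergodicity conjecture of Rudnick--Sarnak \cite{RS}, extended to this setting by Silberman--Venkatesh \cite{SV}, predicts that they equidistribute. There are proofs for Hecke eigenfunctions on some arithmetic quotients \cite{Lin06,SV2}. Without Hecke operators, a first question is whether every quantum limit has a Haar component.

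Anantharaman--Silberman \cite{AS} attacked this question by combining entropy bounds, in the spirit of \cite{Ana,AN}, with the measure rigidity of Einsiedler--Katok--Lindenstrauss \cite{EK03,EKL}. They obtained a Haar component of weight $1/4$ on all compact quotients of $\SL_3(\RR)$. For lattices of $\SL_n(\RR)$ coming from division algebras they obtained the weight $(\frac{n+1}2-t)/(n-t)$, where $t$ is the largest proper divisor of $n$. For general lattices their method stops at $n=4$, where a mixture of measures carried by orbits of Levi subgroups has enough entropy. We prove that there is a Haar component for every $n\geq3$ and every cocompact lattice, and likewise for all the other split simple groups of higher rank except $G_2$. In particular the quantum limits have full support. To our knowledge this too was open for general lattices in these groups, apart from $\SL_3(\RR)$.

The argument has a parallel in the work of Burq--Christianson \cite{BC} on damped waves near a hyperbolic closed geodesic, which builds on \cite{HeSj,CdVP}. They reduce the operator to the generator of dilations. The outgoing part of a wave is then a function of position, the incoming part is a function of momentum, and the Fourier transform relates the two. A stationary wave has to feed itself, so the two parts must also match globally. The passage takes a logarithmic time, and the matching condition determines the loss of amplitude. We write the same kind of condition for the Weyl chamber flow. Here the global constraint is that the incoming and outgoing parts are both distributed according to the quantum limit. It implies that the ergodic components which are thin in some root directions are outweighed by those which are not.

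The proofs use the representation theoretic microlocal lift \cite{Zel,Lin01,SV,NV}, an elementary uncertainty principle for slabs, and the high entropy method of Einsiedler--Katok \cite{EK03,EK05}. Comparing the thin part of a quantum limit with the rest goes back to Faure--Nonnenmacher \cite{FN} and Brooks \cite{Bro}, for cat maps. In rank one, uncertainty principles between the fastest stable and unstable directions underlie the results on supports in \cite{DJ,ADM,KM}. What is new here is a comparison made one root at a time, which can be iterated through the root system.

\subsection{Organization}
In \S\ref{S:matching} we state the main result (Theorem \ref{T:main}) and prove the matching inequality (Theorem \ref{T:match}). In \S\ref{S:SLn} we turn it into a constraint on ergodic components and treat $\SL_n(\RR)$, including the division algebra case (Theorem \ref{T:inner}). In \S\ref{S:other} we treat the remaining root systems.

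\section{Quantum limits: incoming and outgoing waves}
\label{S:matching}

Let $G$ be a connected linear simple Lie group, split over $\RR$, of rank $r\geq2$. Let $K$ be a maximal compact subgroup, $\fg=\fk\oplus\fp$ the Cartan decomposition, and $\fa\subset\fp$ a maximal abelian subspace. Write $A=\exp\fa$, and let $M$ be the centralizer of $A$ in $K$. Let $\Phi$ be the set of roots. The root spaces $\fg_\alpha$ are lines, and $\fg=\fa\oplus\bigoplus_\alpha\fg_\alpha$. We extend elements of $\fa^*$ by zero on the root spaces, and we identify $\fa^*$ with $\fa$ by the Killing form. Fix a set of positive roots, with half sum $\rho$ and unipotent groups $N=\exp\fn$ and $\bar N$.

Let $\Gamma\subset G$ be a cocompact lattice, and put
\[
X=\Gamma\backslash G,\qquad Y=X/K.
\]
The invariant measures $dg$ on $X$, $dy$ on $Y$ and $dk$ on $K$ have mass one. We write $R$ for the representation of $G$ on $L^2(X)$ by right translations.

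Let $u_j\in L^2(Y)$ be normalized joint eigenfunctions of the invariant differential operators, with spectral parameters $\lambda_j$. As in \cite{SV,AS}, we assume that the sequence is \emph{non-degenerate}:
\begin{equation}
\label{E:nondeg}
|\lambda_j|\to\infty,\qquad \lambda_j/|\lambda_j|\to\lambda_\infty,\qquad
\langle\lambda_\infty,\alpha\rangle\neq0\ \text{ for all }\alpha\in\Phi .
\end{equation}
Then $\lambda_j\in\fa^*$ for large $j$, and $u_j$ generates a copy of the irreducible unitary spherical principal series $\pi_{\lambda_j}$ (see \cite{SV}). We realize $\pi_\lambda$ by left translations on the functions satisfying
\[
f(gma\bar n)=a^{\rho-i\lambda}f(g),\qquad m\in M,\ a\in A,\ \bar n\in\bar N .
\]
Restriction identifies this space with $L^2(K/M)$, and also with $L^2(N)=L^2(\fn)$. So there are isometries $\iota_j$ into $L^2(X)$ with
\[
\iota_j\pi_{\lambda_j}(g)=R(g)\iota_j,\qquad \iota_j1=u_j,
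\]
where $1$ is the constant function on $K/M$.

After passing to a subsequence, there is a probability measure $\mu$ on $X$, invariant under $MA$, such that
\begin{equation}
\label{E:lift}
\int_X\varphi\,(\iota_jf)\,\overline{u_j}\,dg\longrightarrow
\int_K\int_Xf(k)\,\varphi(gk^{-1})\,d\mu(g)\,dk
\end{equation}
for all $\varphi\in C(X)$ and $f\in C^\infty(K/M)$. We prove this in Lemma \ref{L:lift}. Up to conventions, $\mu$ is the microlocal lift of \cite{SV}, and we call it a \emph{quantum limit}. Taking $f=1$ shows that its projection to $Y$ is the weak limit of $|u_j|^2dy$.

\begin{theorem}
\label{T:main}
Assume that $G$ is not of type $G_2$. Put $c_G=2^{-9}$ if $G$ has type $E_8$, and $c_G=2^{-r}$ otherwise. Then for every cocompact lattice $\Gamma$, every quantum limit of a non-degenerate sequence satisfies
\[
\mu\geq c_G\,dg .
\]
In particular, for every non-degenerate sequence and every open set $\Omega\subset Y$,
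\[
\liminf_{j\to\infty}\int_\Omega|u_j|^2\,dy\geq c_G\int_\Omega dy .
\]
\end{theorem}

To state the matching inequality, take $H\in\fa$ with $\max_{\alpha\in\Phi}\alpha(H)=1$. We call
\[
F=\{\beta\in\Phi:\beta(H)=1\}
\]
a \emph{face}. It is the set of roots on a face of the convex hull of $\Phi$. By \eqref{E:nondeg}, for $\beta\in F$ we can choose $E_{\pm\beta}\in\fg_{\pm\beta}$ with $\lambda_\infty([E_\beta,E_{-\beta}])=-1$. For $b\in\RR^F$ and $t\in\RR$ put
\[
n^\pm(b)=\exp\Big(\sum_{\beta\in F}b_\beta E_{\pm\beta}\Big),\qquad a_t=\exp(-tH).
\]
The sum of two elements of $F$ is never a root, so $n^+$ and $n^-$ are homomorphisms. Moreover
\begin{equation}
\label{E:expand}
n^\pm(b)\,a_{\pm t}=a_{\pm t}\,n^\pm(e^tb).
\end{equation}
Thus $n^+$ and $n^-$ give the fastest unstable and stable directions of the flow $g\mapsto ga_t$. We use the unitary Fourier transform on $\RR^F$, and $\one_C(D)$ denotes the Fourier multiplier with symbol $\one_C$.

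\begin{theorem}
\label{T:match}
Let $\mu$ be a quantum limit, $F$ a face, and $\Omega,\Omega'\subset X$ open sets. For $y\in X$ put
\[
B_y=\{b\in\RR^F:yn^+(b)\in\Omega\},\qquad C_y=\{c\in\RR^F:yn^-(c)\in\Omega'\}.
\]
Then
\[
\mu(\Omega)+\mu(\Omega')\leq1+\sup_{y,y'\in X}\big\|\one_{B_y}\one_{C_{y'}}(D)\big\|_{L^2(\RR^F)\to L^2(\RR^F)}.
\]
\end{theorem}

The plan of the proof is as follows. From now on we drop the index $j$ and write
\[
h=|\lambda|^{-1},\qquad \xi=h\lambda,\qquad T=\tfrac12\log(1/h),
\]
with all limits taken as $j\to\infty$. At the scale $\sqrt h$, the groups $n^+$ and $n^-$ act by translations and modulations. This lets us describe the eigenfunction near a point $g$ by a function $\psi_g\in L^2(\RR^F)$. The density $|\psi_g|^2$ tells where the wave will be at time $T$, and $|\hat\psi_g|^2$ tells where it was at time $-T$. The main step is to show that both descriptions reproduce $\mu$.

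\subsection{Microlocal constructions}
We work in $L^2(\fn)$. For $Z\in\fg$, write $\exp(-tZ)n=n\exp(-t\Ad(n^{-1})Z)$ with $n=\exp x$, and differentiate at $t=0$. This gives
\[
d\pi_\lambda(Z)=i\lambda(e^{-\ad x}Z)+D_Z .
\]
Here $D_Z$ is a first order operator with polynomial coefficients, independent of $\lambda$. Its vector field at $x=0$ is $-\p_{Z_\fn}$, where $Z_\fn$ is the component of $Z$ in $\fn$. In particular Schwartz functions are smooth vectors. Put
\begin{gather*}
Sw(x)=h^{-\dim\fn/4}w(x/\sqrt h),\qquad Q_Z=h\big(d\pi_\lambda(Z)-i\lambda(Z)\big),\\
\cL_Z=-\p_{Z_\fn}-i\lambda_\infty([x,Z]).
\end{gather*}

\begin{lemma}
\label{L:heis}
If $w$ is a Schwartz function and $Z_1,\dots,Z_k\in\fg$, then
\begin{equation}
\label{E:moments}
\|Q_{Z_1}\cdots Q_{Z_k}Sw\|=h^{k/2}\big(\|\cL_{Z_1}\cdots\cL_{Z_k}w\|+o(1)\big).
\end{equation}
If $w\in L^2(\fn)$ and $Z\in\bigoplus_\alpha\fg_\alpha$, then
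\begin{equation}
\label{E:heis}
\|\pi_\lambda(\exp(\sqrt hZ))Sw-Se^{\cL_Z}w\|\to0 .
\end{equation}
\end{lemma}

\begin{proof}
We have $Q_Z=i\xi(e^{-\ad x}Z-Z)+hD_Z$. Rescaling, we see that $h^{-1/2}S^{-1}Q_ZS-\cL_Z$ is a first order operator whose coefficients are polynomials of bounded degree tending to zero. This gives \eqref{E:moments}. If $Z\in\bigoplus_\alpha\fg_\alpha$, then $\sqrt h\,d\pi_\lambda(Z)=h^{-1/2}Q_Z$. So Duhamel's formula gives \eqref{E:heis} for Schwartz $w$, and the general case follows by density.
\end{proof}

For a positive root $\alpha$, let $x_\alpha$ be the corresponding coordinate on $\fn$. Then $\cL_Z$ is a multiple of $\p_{x_\alpha}$ for $Z\in\fg_\alpha$, and a multiple of $ix_\alpha$ for $Z\in\fg_{-\alpha}$. By \eqref{E:nondeg} these multiples are nonzero when $Z\neq0$. Hence the operators $e^{\cL_Z}$ act irreducibly on $L^2(\fn)$.

\begin{lemma}
\label{L:lift}
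After passing to a subsequence, there is an $MA$-invariant probability measure $\mu$ on $X$ such that
\begin{equation}
\label{E:packet}
|\iota Sw|^2dg\to\|w\|^2\mu\quad\text{weakly, for every }w\in L^2(\fn).
\end{equation}
This measure satisfies \eqref{E:lift}.
\end{lemma}

\begin{proof}
For $\varphi\in C(X)$ let $\cT_\varphi=\iota^*\varphi\,\iota$. Then
\begin{equation}
\label{E:cov}
\pi_\lambda(g)^*\cT_\varphi\pi_\lambda(g)=\cT_{\varphi(\cdot\,g^{-1})}.
\end{equation}
Along a subsequence, $S^*\cT_\varphi S$ converges weakly for every $\varphi$. By \eqref{E:heis}, \eqref{E:cov} and the uniform continuity of $\varphi$, the limit commutes with all the $e^{\cL_Z}$. It is therefore a scalar $\mu(\varphi)$. This defines a probability measure satisfying \eqref{E:packet}. For $g\in MA$, the operator $S^{-1}\pi_\lambda(g)S$ is a fixed unitary operator times a phase, so $\mu$ is $MA$-invariant.

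To prove \eqref{E:lift} we work in $L^2(K/M)$. By \eqref{E:nondeg}, the map $\theta(k)=\Ad(k)\xi$ embeds $K/M$ in $\fp$, uniformly for large $j$. For $Z\in\fp$, the operator $d\pi_\lambda(Z)$ is $i\langle Z,\theta\rangle/h$ plus a first order operator independent of $\lambda$. Put $e_Z=e^{i\langle Z,\theta\rangle/h}$. Duhamel's formula gives
\[
\|\pi_\lambda(\exp Z)f-e_Zf\|\leq C_f(|Z|+|Z|^2/h).
\]
Fix $\delta>0$, and let $Z$ be a centred Gaussian vector in $\fp$ with covariance $\delta^2h$. By \eqref{E:cov}, the left side of \eqref{E:lift} is
\[
\langle\cT_\varphi f,1\rangle=\EE\,\langle\cT_\varphi(e_Zf),e_Z\rangle+O(\delta^2)+o(1).
\]
For $z\in\fp$ let $\gamma_z(k)=c\exp(-\delta^2|\theta(k)-z|^2/h)$, with $c$ chosen so that $\int\gamma_z(k)^2dz=1$. Then
\[
\EE\,e_Z(k)\overline{e_Z(k')}=e^{-\delta^2|\theta(k)-\theta(k')|^2/2h}=\int_\fp\gamma_z(k)\gamma_z(k')\,dz,
\]
and so $\EE\langle\cT_\varphi(e_Zf),e_Z\rangle=\int\langle\cT_\varphi(\gamma_zf),\gamma_z\rangle dz$.

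The measure $\|\gamma_z\|^2dz$ is the law of $\Ad(k)(\xi+\sqrt h\,\zeta)$, where $k$ is uniform in $K$ and $\zeta$ is an independent centred Gaussian with covariance $1/4\delta^2$. Let $v_\zeta$ be $\gamma_{\xi+\sqrt h\zeta}$ divided by its norm. We obtain
\begin{equation}
\label{E:ims}
\langle\cT_\varphi f,1\rangle=\EE\,\big\langle\cT_\varphi(f\,\pi_\lambda(k)v_\zeta),\pi_\lambda(k)v_\zeta\big\rangle+O(\delta^2)+o(1).
\end{equation}

Fix $k$ and $\zeta$. The function $\pi_\lambda(k)v_\zeta$ concentrates at $kM$, so $f$ may be replaced by $f(k)$. With the Iwasawa decomposition $\exp x\in k(x)a(x)\bar N$, the vector $v_\zeta$ becomes $a(x)^{\rho-i\lambda}v_\zeta(k(x))$ in $L^2(\fn)$. Since $\fn\subset\fk\oplus\bar\fn$, we have $\log a(x)=O(|x|^2)$, so $\lambda(\log a(\sqrt hx))$ converges to a quadratic form. Also $(\theta(k(\sqrt hx))-\xi)/\sqrt h$ converges to an injective linear function of $x$. Finally, $v_\zeta$ has Gaussian decay at the scale $\sqrt h$ around the base point of $K/M$. It follows that $S^{-1}v_\zeta$ converges in $L^2(\fn)$ to a unit vector.

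By \eqref{E:packet} and \eqref{E:cov}, the quantity under the expectation in \eqref{E:ims} tends to $f(k)\int\varphi(gk^{-1})d\mu(g)$. We use dominated convergence and then let $\delta\to0$.
\end{proof}

\subsection{Logarithmic times}
We need the invariance of $\mu$ up to time $T$. For this we make quantitative the usual argument with the centre of the enveloping algebra \cite{Zel,Lin01,SV,NV}. Fix a basis $(Z_i)$ of $\fg$ consisting of root vectors and elements of $\fa$. Let $d_0$ be the largest degree in a set of real homogeneous generators of the invariant polynomials on $\fg^*$. For a smooth unit vector $v$ of $\pi_\lambda$, put
\[
\epsilon(v)=\max_{1\leq k\leq d_0}\ \max_{i_1,\dots,i_k}\|Q_{Z_{i_1}}\cdots Q_{Z_{i_k}}v\| .
\]

\begin{lemma}
\label{L:drift}
Let $\varphi\in C^\infty(X)$ and $H\in\fa$. There is $C$ such that, for large $j$ and all smooth unit vectors $v$,
\[
\Big|\int_X(H\varphi)\,|\iota v|^2dg\Big|\leq C\big(h+\epsilon(v)\big).
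\]
\end{lemma}

\begin{proof}
For a polynomial $P$ on $\fg^*$, let $P_h$ be the operator on $C^\infty(X)$ obtained by substituting $hZ_i/i$ for the coordinates and symmetrizing. Let $P$ be one of the generators. Then $P_h$ is symmetric and comes from the centre of the enveloping algebra, so it acts on $\iota v$ by a real scalar. Hence $\langle[P_h,\varphi]\iota v,\iota v\rangle=0$.

On the image of $\iota$, the operator $hZ_i/i$ acts as $\xi(Z_i)+Q_{Z_i}/i$. So any product of at most $d_0$ of these operators maps $\iota v$ to a vector of norm $O(1+\epsilon(v))$. The Leibniz rule now gives
\[
\sum_i\big\langle(Z_i\varphi)\,(\p_iP)_h\iota v,\iota v\big\rangle=O\big(h(1+\epsilon(v))\big).
\]
For the same reason, $(\p_iP)_h\iota v=\p_iP(\xi)\,\iota v+O(\epsilon(v))$ in $L^2(X)$. This proves the estimate with $H$ replaced by $dP(\xi)=\sum_i\p_iP(\xi)Z_i$.

Since $P$ is invariant, $dP(\xi)$ stabilizes the regular element $\xi$, so it lies in $\fa$. By Chevalley's theorem, the restrictions of the $r$ generators to $\fa^*$ generate the Weyl group invariants, and their Jacobian is a nonzero multiple of the product of the positive coroots. By \eqref{E:nondeg}, $H$ is a combination of the $dP(\xi)$ with bounded coefficients.
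\end{proof}

Now fix $H$ and its face $F$. For $\beta\in F$, let $\alpha$ be the positive root among $\pm\beta$, and let $x_\alpha$ be the coordinate along $E_\alpha$. The pair $(\cL_{E_\beta},\cL_{E_{-\beta}})$ equals $(-\p_{x_\alpha},ix_\alpha)$ if $\beta=\alpha$, and $(-ix_\alpha,-\p_{x_\alpha})$ if $\beta=-\alpha$.

Given $w\in L^2(\RR^F)$, take its Fourier transform in the variables of the second kind, and multiply by a fixed normalized Schwartz function of the remaining coordinates of $\fn$. This defines an isometry $\mathcal U:L^2(\RR^F)\to L^2(\fn)$ which maps Schwartz functions to Schwartz functions and satisfies
\begin{equation}
\label{E:U}
\cL_{E_\beta}\,\mathcal U=-\mathcal U\,\p_{x_\beta},\qquad
\cL_{E_{-\beta}}\,\mathcal U=\mathcal U\,ix_\beta\qquad(\beta\in F).
\end{equation}
Put $J=\iota S\,\mathcal U$. This is an isometry from $L^2(\RR^F)$ into $L^2(X)$. With $\tau_bw=w(\cdot-b)$, \eqref{E:heis} gives, in $L^2(X)$,
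\begin{equation}
\label{E:J}
\begin{aligned}
J(\tau_bw)&=R(n^+(\sqrt hb))Jw+o(1),\\
J(e^{ic\cdot x}w)&=R(n^-(\sqrt hc))Jw+o(1).
\end{aligned}
\end{equation}
Let $w_s$ be the positive $L^2$-normalized multiple of $e^{-|x|^2/2s^2}$ on $\RR^F$. Note that $\hat w_s=w_{1/s}$.

\begin{lemma}
\label{L:long}
For $\varphi\in C^\infty(X)$ there is $C$ such that, for every fixed $s\in(0,1]$,
\begin{align*}
\limsup\Big|\int_X\varphi(ga_T)\,|Jw_s|^2dg-\mu(\varphi)\Big|&\leq Cs,\\
\limsup\Big|\int_X\varphi(ga_{-T})\,|Jw_{1/s}|^2dg-\mu(\varphi)\Big|&\leq Cs .
\end{align*}
\end{lemma}

\begin{proof}
Let $v_t=\pi_\lambda(\exp tH)S\,\mathcal Uw_s$ and
\[
I(t)=\int\varphi(ga_t)|Jw_s|^2dg=\int\varphi\,|\iota v_t|^2dg .
\]
Then $I(0)\to\mu(\varphi)$ by \eqref{E:packet}, and $I'(t)=-\int(H\varphi)|\iota v_t|^2dg$.

We estimate $\epsilon(v_t)$ for $0\leq t\leq T$. Let $Z_{i_1},\dots,Z_{i_k}$ have weights $\gamma_1,\dots,\gamma_k\in\Phi\cup\{0\}$. Moving $\pi_\lambda(\exp tH)$ to the left and using \eqref{E:moments}, we get
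\[
\|Q_{Z_{i_1}}\cdots Q_{Z_{i_k}}v_t\|
=\big(\|\cL_{Z_{i_1}}\cdots\cL_{Z_{i_k}}\mathcal Uw_s\|+o(1)\big)\prod_{l=1}^k\sqrt h\,e^{-t\gamma_l(H)},
\]
where the $o(1)$ does not depend on $t$.

A factor in the product equals $e^{t-T}\leq1$ if $\gamma_l\in-F$. Otherwise it is at most $h^\kappa$, for some $\kappa>0$ depending only on $H$. If all the $\gamma_l$ are in $-F$, then by \eqref{E:U} the operators $\cL$ multiply $w_s$ by coordinates, and the norm on the right is at most $Cs$. Therefore
\[
\epsilon(v_t)\leq(Cs+o(1))e^{t-T}+C_sh^\kappa .
\]
Lemma \ref{L:drift} and integration over $[0,T]$ give the first estimate. For the second, time is reversed and the critical weights are those of $F$. The corresponding operators differentiate $w_{1/s}$, which again gives a factor $Cs$.
\end{proof}

\subsection{Matching}
We can now build the functions $\psi_g$.

\begin{proof}[Proof of Theorem \ref{T:match}]
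Fix $s\in(0,1]$ and define
\[
\psi_g(b)=w_{1/s}(b)\,\overline{J(\tau_bw_s)(g)},\qquad g\in X,\ b\in\RR^F .
\]
This is a unit vector of $L^2(X\times\RR^F)$. Let $\varphi,\varphi'\in C^\infty(X;[0,1])$ be supported in $\Omega$ and $\Omega'$ respectively.

\emph{Outgoing part.} By \eqref{E:expand} we have $ga_Tn^+(b)=gn^+(\sqrt hb)a_T$. Using \eqref{E:J}, dominated convergence in $b$, and the invariance of $dg$, we get
\begin{equation}
\label{E:out}
\iint\varphi(ga_Tn^+(b))\,|\psi_g(b)|^2\,db\,dg=\int\varphi(ga_T)|Jw_s|^2dg+o(1).
\end{equation}

\emph{Incoming part.} We have $\hat\psi_g(c)=\overline{J(f_c)(g)}$, where
\[
f_c=(2\pi)^{-|F|/2}\int e^{ic\cdot b}\,w_{1/s}(b)\,\tau_bw_s\,db,\qquad
\hat f_c(\eta)=w_{1/s}(\eta)\,w_s(\eta-c).
\]
The function $\tilde f_c=w_{1/s}(c)\,e^{ic\cdot x}w_{1/s}$ has Fourier transform $w_{1/s}(c)w_s(\eta-c)$. Hence
\[
\Big(\int\|f_c-\tilde f_c\|^2dc\Big)^{1/2}\leq\|\nabla w_{1/s}\|\,\big\||x|w_s\big\|\leq Cs^2 .
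\]
We replace $f_c$ by $\tilde f_c$ and argue as before, using $ga_{-T}n^-(c)=gn^-(\sqrt hc)a_{-T}$. This gives
\begin{equation}
\label{E:in}
\iint\varphi'(ga_{-T}n^-(c))\,|\hat\psi_g(c)|^2\,dc\,dg=\int\varphi'(ga_{-T})|Jw_{1/s}|^2dg+O(s^2)+o(1).
\end{equation}

\emph{Conclusion.} Let $\sigma$ be the supremum in the statement. Two orthogonal projections satisfy $\|\Pi+\Pi'\|\leq1+\|\Pi\,\Pi'\|$. So for almost every $g$, with $y=ga_T$ and $y'=ga_{-T}$,
\[
\|\one_{B_y}\psi_g\|^2+\|\one_{C_{y'}}\hat\psi_g\|^2\leq(1+\sigma)\|\psi_g\|^2 .
\]
The left sides of \eqref{E:out} and \eqref{E:in} therefore add up to at most $1+\sigma$. By Lemma \ref{L:long},
\[
\mu(\varphi)+\mu(\varphi')\leq1+\sigma+C_{\varphi,\varphi'}\,s .
\]
We let $s\to0$, and then take the supremum over $\varphi$ and $\varphi'$.
\end{proof}

\section{Haar components: the case of $\SL_n(\RR)$}
\label{S:SLn}

We now draw the consequences of Theorem \ref{T:match} for the ergodic components of $\mu$. The argument is valid for every $G$ up to and including Lemma \ref{L:double}. We then prove Theorem \ref{T:main} in type $A$, together with the following improvement.

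\begin{theorem}
\label{T:inner}
Let $G=\SL_n(\RR)$, $n\geq3$. Let $\Gamma$ be the group of norm one units of an order in a central division algebra of degree $n$ over $\QQ$ which splits over $\RR$. Then every quantum limit of a non-degenerate sequence satisfies $\mu\geq\frac12\,dg$.
\end{theorem}

The bound in \cite{AS} equals $1/2$ when $n$ is prime and is smaller otherwise. For even $n$ it is $1/n$.

We need four facts about an $A$-invariant probability measure $\mu$ on $X$. They are proved in \cite{EK03,EK05}, and \cite[\S\S6--9]{EL} gives a complete account. Put $U_\alpha=\exp\fg_\alpha$ and $U^H=\exp\bigoplus_{\alpha(H)>0}\fg_\alpha$. Let $\mu_y^U$ denote the leafwise measures of $\mu$ along one of these groups $U$. A leafwise measure is called trivial if it is a point mass at the identity.

\begin{enumerate}
\item[(R1)] There is a set of full measure such that $u\in\supp\mu_y^U$ whenever $u\in U$ and both $y$ and $yu$ belong to that set. Almost everywhere, $\mu_y^U$ is also the leafwise measure of the $A$-ergodic component of $y$.
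\item[(R2)] Almost everywhere, $\mu_y^{U^H}$ is proportional to the image under multiplication of the product of the $\mu_y^{U_\alpha}$, $\alpha(H)>0$, taken in a suitable order.
\item[(R3)] Let $\nu$ be $A$-ergodic. There are numbers $s_\alpha\geq0$ such that the entropy of $\exp H$ is $\sum_\alpha s_\alpha\max(\alpha(H),0)$ for all $H\in\fa$. The measures $\nu_y^{U_\alpha}$ are almost all trivial if $s_\alpha=0$, and almost all nontrivial if $s_\alpha>0$.
\item[(R4)] Let $\nu$ be $A$-ergodic, and let $\alpha,\beta$ be linearly independent roots. For almost every $y$, $\nu$ is invariant under the commutators of elements of $\supp\nu_y^{U_\alpha}$ with elements of $\supp\nu_y^{U_\beta}$.
\end{enumerate}

Define
\[
\Psi(y)=\{\alpha\in\Phi:\mu_y^{U_\alpha}\text{ is nontrivial}\}.
\]
We write $\ZZ\Theta$ for the group generated by a set of roots $\Theta$. The next proposition is a routine consequence of (R1)--(R4); compare \cite{EK03,EKL}.

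\begin{proposition}
\label{P:rigid}
There is a Borel set $X_0$ of full measure with the following properties.
\begin{enumerate}
\item For $y\in X_0$ we have $\Psi(y)=\Phi\cap\ZZ\Psi(y)$.
\item The restriction of $\mu$ to $\{y\in X_0:\Psi(y)=\Phi\}$ is a multiple of $dg$.
\item Let $F$ be a face. If $y$ and $yn^\pm(b)$ are in $X_0$, then $b_\beta=0$ for every $\beta\in F\setminus\Psi(y)$.
\end{enumerate}
\end{proposition}

\begin{proof}
By (R1) and (R3), $\Psi(y)$ is constant on almost every ergodic component $\nu$, with value $\Psi=\{\alpha:s_\alpha>0\}$.

Suppose that $\alpha,\beta\in\Psi$ and that $\alpha+\beta$ is a root. Choose $H$ with $\alpha(H)>0$ and $\beta(H)>0$. The stabilizer of $\nu$ in $U^H$ is closed and normalized by $A$. It is connected, since conjugation by $\exp(-tH)$ contracts $U^H$. So it is the exponential of a sum of root spaces. By (R4) it contains the commutator of nontrivial elements of $U_\alpha$ and $U_\beta$. The logarithm of this commutator has a nonzero component in $\fg_{\alpha+\beta}$. Hence
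\begin{equation}
\label{E:closed}
\nu\text{ is }U_{\alpha+\beta}\text{-invariant, and in particular }\alpha+\beta\in\Psi .
\end{equation}

It follows that any root $\gamma=\gamma_1+\dots+\gamma_k$ with all $\gamma_i\in\Psi$ lies in $\Psi$. Indeed $\langle\gamma,\gamma_i\rangle>0$ for some $i$, so either $\gamma=\gamma_i$ or $\gamma-\gamma_i$ is a root, and we use induction on $k$.

A map and its inverse have the same entropy, so $\sum_{\alpha\in\Psi}s_\alpha\alpha=0$. The roots lie in a lattice, so there is also such a relation with positive integer coefficients. Thus $-\alpha$ is a sum of elements of $\Psi$ for each $\alpha\in\Psi$. Hence $\Psi=-\Psi$, and (1) follows.

In an irreducible root system of rank at least two, every root is a sum of two roots. If $\Psi=\Phi$, then \eqref{E:closed} shows that $\nu$ is invariant under every $U_\gamma$, hence under $G$. This proves (2).

Finally, let $H$ define the face $F$. By (R2) and (1), $\mu_y^{U^H}$ is supported in the group
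\[
\exp\bigoplus_{\alpha\in\Psi(y),\ \alpha(H)>0}\fg_\alpha .
\]
By (R1), this group contains $n^+(b)$ if $y$ and $yn^+(b)$ lie in a suitable set of full measure. The same holds for $-H$ and $n^-$. There are finitely many faces, so (3) follows.
\end{proof}

Property (3) says that typical points on a leaf lie on a coordinate hyperplane. The uncertainty principle we need is the following.

\begin{lemma}
\label{L:slab}
Let $L\geq1$, and let $B,C\subset\RR^m$ be open sets. Assume that any two points $x,x'$ of $B$ with $|x-x'|\leq4L$ satisfy $|x_1-x_1'|\leq1/L$, and that the same holds for $C$. Then
\[
\|\one_B\one_C(D)\|^2\leq C_m/L,
\]
where $C_m$ depends only on $m$.
\end{lemma}

\begin{proof}
Let $f\in L^2$, with $\hat f=0$ outside $C$. Take a Schwartz function $\phi$ with $\|\phi\|=1$ and with $\hat\phi$ supported in the unit ball. Put $f_z=\phi(\cdot-z)f$. Then $\int\|f_z\|^2dz=\|f\|^2$, and
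\[
\|\one_Bf\|^2\leq\int\|\one_{B\cap\{|x-z|\leq L\}}f_z\|^2dz+\|f\|^2\int_{|x|>L}|\phi|^2dx .
\]
The last integral is $O(1/L)$.

The function $\hat f_z$ vanishes outside the unit neighbourhood of $C$. By assumption, this neighbourhood meets any segment of length $2L$ parallel to the first axis in a set of measure at most $3$. Also $B\cap\{|x-z|\leq L\}$ lies in a slab $\{|x_1-t|\leq1/L\}$.

Take a Schwartz function $\chi$ on $\RR$ with $|\chi|\geq1$ on $[-1,1]$ and $\supp\hat\chi\subset[-1,1]$. The Fourier transform of $\chi(L(x_1-t))f_z$ is the convolution of $\hat f_z$, in the first variable, with a function of size $O(1/L)$ supported in $[-L,L]$. By the Cauchy--Schwarz inequality, its squared modulus at $\eta=(\eta_1,\eta')$ is at most a constant times
\[
L^{-2}\int_{|\zeta-\eta_1|\leq L}|\hat f_z(\zeta,\eta')|^2d\zeta .
\]
Integrating in $\eta$, we find that the mass of $f_z$ in the slab is $O(1/L)\|f_z\|^2$. It remains to integrate in $z$.
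\end{proof}

Now let $\mu$ be a quantum limit, and let $p$ be the law of $\Psi(y)$ under $\mu$. It is a probability measure on the finite set of subsets of $\Phi$. By Proposition \ref{P:rigid},
\begin{equation}
\label{E:haar}
\mu\geq p_0\,dg,\qquad p_0:=p\{\Psi=\Phi\}.
\end{equation}
The matching condition forbids a root of a face to be missing from the incoming and outgoing waves at once.

\begin{proposition}
\label{P:key}
Let $F$ be a face. Let $\cE$ and $\cE'$ be collections of subsets of $\Phi$ such that $F\not\subset\Psi\cup\Psi'$ for all $\Psi\in\cE$ and $\Psi'\in\cE'$. Then
\[
p(\cE)+p(\cE')\leq1 .
\]
\end{proposition}

\begin{proof}
For each $\Psi\subset\Phi$, choose a compact set $X_\Psi\subset\{y\in X_0:\Psi(y)=\Psi\}$, possibly empty. Fix $L\geq1$. By Proposition \ref{P:rigid}(3) and compactness, there is an open set $\Omega_\Psi\supset X_\Psi$ such that
\[
y,\ yn^\pm(b)\in\Omega_\Psi,\quad|b|\leq4L,\quad\beta\in F\setminus\Psi
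\quad\Longrightarrow\quad|b_\beta|\leq1/L .
\]
We apply Theorem \ref{T:match} to $\Omega=\bigcup_{\Psi\in\cE}\Omega_\Psi$ and $\Omega'=\bigcup_{\Psi'\in\cE'}\Omega_{\Psi'}$. The sets $B_y$ and $C_{y'}$ are then finite unions of sets $B_\Psi$ and $C_{\Psi'}$, and
\[
\|\one_{B_y}\one_{C_{y'}}(D)\|\leq\sum_{\Psi\in\cE,\,\Psi'\in\cE'}\|\one_{B_\Psi}\one_{C_{\Psi'}}(D)\| .
\]
For each pair $\Psi,\Psi'$, pick $\beta\in F\setminus(\Psi\cup\Psi')$. Since $n^\pm$ are homomorphisms, Lemma \ref{L:slab} applies to $B_\Psi$ and $C_{\Psi'}$ in the coordinate $\beta$. Hence
\[
\sum_{\Psi\in\cE}\mu(X_\Psi)+\sum_{\Psi'\in\cE'}\mu(X_{\Psi'})\leq1+O(L^{-1/2}).
\]
We let $L\to\infty$ and use the inner regularity of $\mu$.
\end{proof}

For a set of roots $\Theta$, put $q(\Theta)=p\{\Psi\supset\Theta\}$.

\begin{lemma}
\label{L:double}
Let $\Theta$ be a nonempty subset of a face. Let $\Theta'$ be a set of roots such that $\ZZ\Theta'$ contains the difference of any two elements of $\Theta$. Then $q(\Theta)\geq\frac12q(\Theta')$.
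\end{lemma}

\begin{proof}
Apply Proposition \ref{P:key} to $\cE=\{\Psi\cap\Theta=\emptyset\}$ and $\cE'=\{\Psi\not\supset\Theta\}$. This gives
\[
p\{\Psi\cap\Theta=\emptyset\}\leq q(\Theta).
\]
If $\Psi\supset\Theta'$ and $\Psi=\Phi\cap\ZZ\Psi$, then $\Psi$ either contains $\Theta$ or is disjoint from it. Thus $q(\Theta')\leq2q(\Theta)$.
\end{proof}

We say that $\Theta_1,\dots,\Theta_k$ is a \emph{chain} if each pair $(\Theta_l,\Theta_{l-1})$ satisfies the hypothesis of Lemma \ref{L:double}, with $\Theta_0=\emptyset$. By the lemma and Proposition \ref{P:rigid}(1), every chain satisfies
\begin{equation}
\label{E:chain}
q(\Phi\cap\ZZ\Theta_k)=q(\Theta_k)\geq2^{-k}.
\end{equation}
In view of \eqref{E:haar}, a chain of length $r$ whose last term generates the root lattice proves $\mu\geq2^{-r}dg$. The last assertion of Theorem \ref{T:main} follows from the first, since every subsequence of $(u_j)$ has a further subsequence with a quantum limit.

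\begin{proof}[Proof of Theorem \ref{T:main} in type $A_r$]
The roots are $e_i-e_l$, with $0\leq i,l\leq r$ and $i\neq l$. For $1\leq k\leq r$ put
\[
\Theta_k=\{e_k-e_i:0\leq i<k\}.
\]
This set lies in the face defined by the coefficient of $e_k$. Its differences $e_i-e_l$, $i,l<k$, belong to $\ZZ\Theta_{k-1}$. Finally, $\Theta_r$ generates the root lattice.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:inner}]
By Proposition \ref{P:rigid}(1), $\Psi(y)$ is the set of roots $e_i-e_l$ with $i$ and $l$ in the same block of a partition of the $n$ indices. We use the classification on which the bound of \cite{AS} rests (see \cite{EKL,AS}): for these lattices, the blocks of any $A$-ergodic measure all have the same size. So $p$-almost every $\Psi\neq\Phi$ has blocks of size at most $n/2$.

Let $\cE=\cE'$ be the collection of the $\Psi$ with blocks of size at most $n/2$, and let $F=\{e_0-e_i:i\neq0\}$. Each $\Psi\in\cE$ contains at most $n/2-1$ of the $n-1$ roots of $F$. Hence two of them cannot cover $F$. Proposition \ref{P:key} gives $2(1-p_0)\leq1$.
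\end{proof}

\section{Haar components: the other split groups}
\label{S:other}

What remains of Theorem \ref{T:main} is a computation in each root system. We use chains where we can, and a counting argument for $E_8$ and $F_4$.

\begin{proof}[End of the proof of Theorem \ref{T:main}]
\emph{Type $B_r$.} The roots are $\pm e_i$ and $\pm e_i\pm e_l$. The set
\[
\Theta_k=\{e_k\}\cup\{e_k\pm e_i:i<k\}
\]
lies in the face defined by $H=e_k$. It generates $\ZZ e_1+\dots+\ZZ e_k$, and its differences lie in $\ZZ\Theta_{k-1}$. So $\Theta_1,\dots,\Theta_r$ is a chain, and $p_0\geq2^{-r}$.

\smallskip
\emph{Types $C_r$ and $D_r$.} The roots are $\pm e_i\pm e_l$, together with $\pm2e_i$ in type $C_r$. For $k<r$ put
\[
\Theta_k=\{e_{k+1}-e_i:i\leq k\}.
\]
This set lies in the face defined by $H=\frac12(e_{k+1}-e_1-\dots-e_k)$. Let $\Theta_r$ be the set of roots of the form $e_i+e_l$, with $i=l$ allowed in type $C_r$. It is the face defined by $H=\frac12\sum e_i$, and it generates the root lattice. Its differences are integer vectors with sum zero, so they lie in $\ZZ\Theta_{r-1}$. Again $p_0\geq2^{-r}$.

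\smallskip
\emph{Types $E_6$ and $E_7$.} We realize the root lattice as the group of integer vectors $d\ell-\sum_{i=1}^rm_ie_i$ with $3d=\sum m_i$. The roots are
\[
e_{i_1}-e_{i_2},\qquad\pm(\ell-e_{i_1}-e_{i_2}-e_{i_3}),\qquad\pm(2\ell-e_{i_1}-\dots-e_{i_6}),
\]
with distinct indices. Each coordinate $m_k$ takes the values $0,\pm1$ on roots, so it defines a face.

For $k\geq4$, let $\Lambda_k$ be the sublattice on which $m_i=0$ for all $i>k$. It is generated by $\ell-e_1-e_2-e_3$ and the $e_i-e_l$ with $i,l\leq k$. Put
\begin{align*}
\Theta_k&=\{e_i-e_{k+1}:i\leq k\}&&(k\leq3),\\
\Theta_4&=\{\ell-e_{i_1}-e_{i_2}-e_{i_3}:i_1<i_2<i_3\leq4\},\\
\Theta_k&=\{\alpha\in\Phi\cap\Lambda_k:m_k(\alpha)=1\}&&(5\leq k\leq r).
\end{align*}
For $k\neq4$, $\Theta_k$ lies in a face defined by a coordinate. The linear form $d-\frac12\sum_{i>4}m_i$ has absolute value at most $1$ on the roots and equals $1$ on $\Theta_4$, so $\Theta_4$ also lies in a face. For $k\geq4$ we have $\ZZ\Theta_k=\Lambda_k$. For every $k$, the differences of elements of $\Theta_k$ lie in $\ZZ\Theta_{k-1}$. Hence $p_0\geq2^{-r}$.

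\smallskip
\emph{Type $E_8$.} We realize the roots in $\RR^9/\RR(e_0+\dots+e_8)$ as $e_{i_1}-e_{i_2}$ and $\pm(e_{i_1}+e_{i_2}+e_{i_3})$, with distinct indices. The roots of the first kind form a subsystem $\Sigma$ of type $A_8$. The lattice $\ZZ\Sigma$ has index $3$ in the root lattice, and $\Phi\cap\ZZ\Sigma=\Sigma$.

The linear form equal to $8/9$ on $e_k$ and to $-1/9$ on the other $e_i$ takes the values $0$, $\pm1$, $\pm\frac13$, $\pm\frac23$ on the roots. So the chain used in type $A_8$ is still a chain here, and $q(\Sigma)\geq2^{-8}$ by \eqref{E:chain}. The Weyl group permutes the faces, so the same bound holds for every conjugate $\Sigma'$ of $\Sigma$.

The stabilizer of $\Sigma$ in the Weyl group embeds in the automorphism group of $A_8$, which has order $2\cdot9!$. Hence there are at least
\[
696729600/(2\cdot9!)=960
\]
conjugates. Since the index $3$ is prime, a set $\Psi=\Phi\cap\ZZ\Psi$ containing $\Sigma'$ equals $\Sigma'$ or $\Phi$. Thus $p\{\Psi=\Sigma'\}\geq2^{-8}-p_0$ for each conjugate, and
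\[
960\,(2^{-8}-p_0)\leq1-p_0 .
\]
This gives $p_0\geq11/3836>2^{-9}$.

\smallskip
\emph{Type $F_4$.} There are $24$ long roots $\pm e_i\pm e_l$, and $24$ short roots $\pm e_i$ and $\frac12(\pm e_1\pm e_2\pm e_3\pm e_4)$. The face defined by $H=e_1$ contains roots of both lengths. By the action of the Weyl group, every root lies in a face. So Lemma \ref{L:double} gives $q(\{\alpha\})\geq1/2$ for all $\alpha\in\Phi$.

Give weight $4$ to each short root and weight $1$ to each long root. Then $\Phi$ has weight $120$, and the expected weight of $\Psi$ is at least $60$. By Borel--de Siebenthal \cite{BdS}, the maximal proper closed subsystems have type $B_4$, $C_3\times A_1$ or $A_2\times A_2$. Their numbers of short and long roots are $(8,24)$, $(12,8)$ and $(6,6)$, so their weights are at most $56$. Hence
\[
120\,p_0+56\,(1-p_0)\geq60,
\]
that is, $p_0\geq2^{-4}$.

\smallskip
Together with \eqref{E:haar}, this completes the proof of Theorem \ref{T:main}.
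\end{proof}

\begin{remark}
In type $G_2$ the short roots lie in the interior of the convex hull of $\Phi$, so Proposition \ref{P:key} says nothing about them. It does not exclude a quantum limit carried by closed orbits of the subgroup generated by the long roots. For a group which is not split, the root spaces can have dimension greater than one, and nontrivial leafwise measures along all roots need not force Haar measure. We make no claim in these cases, nor for sequences which violate \eqref{E:nondeg}. The conjectured weight of the Haar component is of course $1$.
\end{remark}

\end{document}
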